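\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\K{\mathbb{K}}
\renewcommand\P{\mathbb{P}}
\newcommand\eps{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bs}{\mathbf s}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Monodromy of hypersurface sections]{The $p$-adic monodromy of hypersurface sections via Cartier operators}
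\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The $p$-adic \'etale cohomology of the hypersurface sections of a smooth projective variety in characteristic $p$ is a local system on an open subset of the linear system. In this paper, we show that its monodromy is big in large degree. For every variety of dimension at least two and every $p$, we prove that the monodromy group modulo $p$ is constrained only by its determinant and by an explicit space of fixed vectors of bounded dimension. Consequently, for odd $p$ and under two cohomological conditions, the monodromy group of the vanishing cohomology contains $\SL_r(\Z_p)$. No ordinarity or liftability is assumed. As an application, we obtain the Cohen-Lenstra moments at the prime $p$ for curves on a surface over large finite fields.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic question about a linear system is how large the monodromy group of its members is. For $\ell$-adic cohomology, the Picard-Lefschetz formula leads to big monodromy theorems for hypersurface sections of an arbitrary smooth projective variety (\cite[4.4]{Del}; see \cite{Beau} for integral results in projective space). For $p$-adic \'etale cohomology in characteristic $p$, the model is the theorem of Igusa (\cite{Igusa}) that the monodromy group of ordinary elliptic curves is $\Z_p^\times$. Picard-Lefschetz theory is not available here: the local system ramifies wildly along the locus where the $p$-rank drops, and little is known about this locus. The aim of this paper is to prove a big monodromy theorem at $p$ for the hypersurface sections of an arbitrary variety.

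Let $X$ be a smooth projective variety of dimension $n\geq 2$ over an algebraically closed field $k$ of characteristic $p>0$, and $A$ be an ample divisor on $X$. We put $L=dA$. Let $\bs$ be the generic section of $L$, and $Z=\{\bs=0\}$ be the geometric generic member of $|L|$. We consider the vector space
$$
V:=\Hom\left(H^n_c(X\setminus Z,\F_p),\F_p\right),
$$
and we denote by $G\subseteq\GL(V)$ its monodromy group. If $C$ is the Cartier operator, then $V$ is the space of sections $\omega$ of $K_X+L$ such that $C(\bs^{p-1}\omega)=\omega$. Its dimension has order $d^n$. See Section \ref{repsec} for details.

Our first result describes the invariant subspaces of $V$.

\begin{theoremalpha}[=Theorem \ref{irrthm}]\label{main1}
For all sufficiently large $d$, the following hold.
\begin{enumerate}
\item[$(1)$] Every proper $G$-submodule of $V$ is contained in the space $V^G$ of fixed vectors.
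\item[$(2)$] The fixed vectors are the vectors $D(\bs)$, where $D:\mc O_X(L)\to\mc O_X(K_X+L)$ is an $\mc O_X^p$-linear map such that $C(s^{p-1}D(s))=D(s)$ for all $s\in H^0(X,L)$. The dimension of $V^G$ is bounded independently of $d$.
\item[$(3)$] If $p$ is odd, then every such $D$ is a differential operator of order at most one.
\end{enumerate}
\end{theoremalpha}

To prove Theorem \ref{main1}, we attach to each submodule a space of vector-valued polynomials in the coefficients of $\bs$. The Cartier operator lowers degrees, so it is enough to study the polynomials of degree at most one. A nonzero constant generates everything, and in the absence of constants the linear polynomials are local operators on $X$.

The main result says that, apart from the determinant, the fixed vectors are the only constraint on $G$.

\begin{theoremalpha}[=Theorem \ref{modpthm}]\label{main2}
For all sufficiently large $d$, we have
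$$
G\cap\SL(V)=\{\gamma\in\SL(V)\mid \gamma v=v\text{ for all }v\in V^G\}.
$$
In particular, if $p=2$, then $G$ is the pointwise stabilizer of $V^G$ in $\GL(V)$.
\end{theoremalpha}

To prove Theorem \ref{main2}, we run the same argument on $X\times X$ to control the symmetric and exterior squares of $V/V^G$. The hypothesis $n\geq2$ enters through the codimension of the diagonal. We then apply the theorems of Aschbacher and Liebeck on subgroups of finite linear groups. The latter depends on the classification of finite simple groups.

Next we pass to $\Z_p$-coefficients. For large $d$, the \emph{vanishing cohomology}
$$
\Lambda:=H^{n-1}(Z,\Z_p)/H^{n-1}(X,\Z_p)
$$
is a free $\Z_p$-module.

\begin{theoremalpha}[=Theorem \ref{padicthm}]\label{main3}
Assume that $p$ is odd and $H^n(X,\Z_p)$ is torsion-free. Then the monodromy group of $\Lambda$ contains $\SL(\Lambda)$ for every sufficiently large $d$ such that the map
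$$
\cup\, c_1(L):H^0(X,\Omega_X^{n-1})\to H^1(X,\Omega_X^n)
$$
is injective.
\end{theoremalpha}

The last condition is automatic if $H^0(X,\Omega_X^{n-1})=0$, and it cannot be omitted (Example \ref{logex}). We do not determine the image of the determinant character in Theorems \ref{main2} and \ref{main3}. It is not needed for the following application.

\begin{corollaryalpha}[=Corollary \ref{clcor}]\label{maincor}
Let $X$ be a smooth projective geometrically connected surface over a finite field $\F_q$ of odd characteristic $p$ with $H^1(X_{\overline\F_q},\F_p)=0$ and $H^0(X,\Omega^1_X)=0$. Let $A$ be an ample divisor on $X$, and $M$ be a finite abelian $p$-group. For every sufficiently large $d$, the average number of injections
$$
M\to\Jac(Y)(\F_{q^\nu})
$$
over the smooth curves $Y\in|dA|(\F_{q^\nu})$ tends to $1$ as $\nu\to\infty$.
\end{corollaryalpha}

These are the moments of the Cohen-Lenstra distribution. The corollary applies, for instance, to all K3 surfaces in odd characteristic, including the supersingular ones.

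Igusa's theorem was extended to abelian varieties by Faltings-Chai (\cite{FC}), to the moduli space of curves by Ekedahl (\cite{Ek}), and to $p$-rank strata of curves and hyperelliptic curves by Achter-Pries (\cite{AP1}, \cite{AP2}). The proofs for curves use degenerations that preserve the $p$-rank. Our proof does not require knowing the exact $p$-rank of any member of $|L|$. For general families, the parabolicity theorem of D'Addezio (\cite[Theorem 1.1.1]{DA}) describes the algebraic monodromy group of an $F$-isocrystal in terms of the overconvergent one. It concerns Zariski closures, and does not give the image modulo $p$. Cais-Ellenberg-Zureick-Brown (\cite{CEZ}) proposed Cohen-Lenstra heuristics at the characteristic, and found an unexpected rational $2$-torsion point for plane curves of odd degree in characteristic two. Castryck-Streng-Testa (\cite{CST}) extended this observation to other families of curves. Example \ref{twoex} gives a fixed vector of this kind in every dimension.

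The paper is organized as follows. Section \ref{prelimsec} collects standard facts on Cartier operators, \'etale cohomology, and linear groups. In Section \ref{repsec}, we construct the polynomials attached to a submodule and bound the order of $G$ from below. Section \ref{gensec} treats the constant polynomials. We prove Theorem \ref{main1} in Section \ref{irrsec} and Theorem \ref{main2} in Section \ref{modpsec}. Section \ref{padicsec} contains the proofs of Theorem \ref{main3} and Corollary \ref{maincor}.

\section{Preliminaries}\label{prelimsec}

In this section, we fix notation and state the results that we quote. Throughout the paper, $X$, $A$, and $L=dA$ are as in the introduction, and a \emph{point} of $X$ means a closed point. We do not distinguish between a divisor and its line bundle. The meaning of $d\gg0$ depends only on $X$ and $A$. All \'etale cohomology groups are taken over algebraically closed fields.

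\subsection{Semilinear maps}\label{semisubsec}
Let $M$ be a finite-dimensional vector space over an algebraically closed field $\Omega$ of characteristic $p$, and $T$ be a $p^{-1}$-linear endomorphism of $M$. Write $M^T$ for the $\F_p$-space of fixed vectors. Then $M$ is the direct sum of $M^T\otimes_{\F_p}\Omega$ and a subspace on which $T$ is nilpotent. The functor $M\mapsto M^T$ is exact, and it commutes with tensor products and with extensions of algebraically closed fields. The same holds for $p$-linear maps (see \cite[Section 1]{KatzSGA}).

\subsection{Cartier operators}\label{cartiersubsec}
For a divisor $M$ on $X$, the Cartier operator gives an additive map of sheaves
$$
C:\mc O_X(K_X+pM)\to\mc O_X(K_X+M)
$$
with $C(f^p\omega)=fC(\omega)$. For a point $x$ with local coordinates $x_1,\ldots,x_n$, we put
$$
Q_x:=\mc O_{X,x}/(x_1^p,\ldots,x_n^p),
$$
and we let $\tau:Q_x\to k$ be the coefficient of $(x_1\cdots x_n)^{p-1}$. The pairing $(f,g)\mapsto\tau(fg)$ is perfect. With respect to $dx_1\wedge\cdots\wedge dx_n$, the value of $C(f)$ at $x$ is $\tau(f)^{1/p}$. More generally, for $q=p^e$,
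\begin{equation}\label{fedder}
C^e(f\cdot\mc O_X(K_X))=\mc O_X(K_X)\text{ at }x\quad\Longleftrightarrow\quad f\notin(x_1^q,\ldots,x_n^q).
\end{equation}
We use local trivializations to regard sections of line bundles as elements of $Q_x$. If $F$ is the relative Frobenius, then $Q_x$ is the fiber of the vector bundle $F_*\mc O_X(M)$ at $F(x)$. The Cartier operator of $X\times X$ is $C\boxtimes C$, and we also denote it by $C$.

\subsection{\'Etale cohomology}\label{etalesubsec}
Let $Z=\{s=0\}\in|L|$. By the Artin-Schreier sequence, $H^i_c(X\setminus Z,\F_p)$ is the space of Frobenius fixed vectors in $H^i(X,-Z)$. The Frobenius is adjoint to $C$ under Serre duality. Hence $H^n_c(X\setminus Z,\F_p)$ is dual to
$$
V_s:=\{\omega\in H^0(X,K_X+L)\mid C(s^{p-1}\omega)=\omega\}.
$$
The surjection $H^n_c(X\setminus Z,\F_p)\to H^n(X,\F_p)$ is dual to the inclusion of $s\cdot H^0(X,K_X)^C$ in $V_s$.

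For $d\gg0$, we have $H^i(X,-L)=0$ for $i\neq n$. Then $H^n_c(X\setminus Z,\Z_p)$ is free, its reduction is $H^n_c(X\setminus Z,\F_p)$, and there is an exact sequence
\begin{equation}\label{vanseq}
0\to\Lambda\to H^n_c(X\setminus Z,\Z_p)\to H^n(X,\Z_p)\to0.
\end{equation}
We also have $H^n(X,\Z_p)/p=H^n(X,\F_p)$, since the cohomology of $X$ vanishes in degrees greater than $n$.

\subsection{Linear groups}
We use the classification of large subgroups in the following form.

\begin{theorem}[Aschbacher, Liebeck]\label{althm}
Let $W$ be an $\F_p$-vector space of sufficiently large dimension $r$, and $H\subseteq\GL(W)$ be an irreducible subgroup of order greater than $p^{4r}$ which does not contain $\SL(W)$. Then one of the following holds.
\begin{enumerate}
\item[$(1)$] $H$ permutes the summands of a decomposition $W=\bigoplus W_i$ with $\dim W_i=m\leq r/2$ for all $i$.
\item[$(2)$] $W$ is a vector space of dimension $m\geq2$ over a proper extension $\F$ of $\F_p$, and $H$ acts semilinearly.
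\item[$(3)$] $W=W_1\otimes W_2$ with $\dim W_i\geq2$, and $H\subseteq\GL(W_1)\otimes\GL(W_2)$.
\item[$(4)$] $H$ preserves up to scalars a nonzero alternating form or, for odd $p$, a nonzero symmetric form.
\end{enumerate}
\end{theorem}

These are the classes $\mc C_2,\mc C_3,\mc C_4,\mc C_8$ of \cite{Asch}. The class $\mc C_5$ is empty over a prime field. The groups in $\mc C_6$ and $\mc C_7$ and the semilinear group of $\F_{p^r}$ have order less than $p^{4r}$ for large $r$. By \cite{Lie}, the remaining maximal subgroups have order less than $p^{3r}$ modulo scalars, except for alternating and symmetric groups on their fully deleted permutation modules, which satisfy $(4)$. See also \cite[Theorems 1.2.1 and 5.2.4]{KL}.

\begin{theorem}\label{slthm}
For sufficiently large $r$, the following hold.
\begin{enumerate}
\item[$(1)$] {\rm(\cite{Bell})} $H^1(\SL_r(\F_p),\F_p^r)=0$.
\item[$(2)$] {\rm(\cite[Theorem 1.3]{Vasiu})} A closed subgroup of $\SL_r(\Z_p)$ which surjects onto $\SL_r(\F_p)$ is equal to $\SL_r(\Z_p)$.
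\end{enumerate}
\end{theorem}

\section{Construction and basic properties of the monodromy representation}\label{repsec}

In this section, we describe $V$ and its submodules by polynomials, and we show that $G$ is large. We put
$$
S:=H^0(X,L)\quad\text{and}\quad E:=H^0(X,K_X+L).
$$
From now on, $d$ is so large that $S\to Q_x\oplus Q_y$ is surjective for all points $x\neq y$.

Let $R$ be the ring of polynomial functions on $S$, let $\K$ be its fraction field, and let $\Omega$ be an algebraic closure of $\K$. For any basis $s_1,\ldots,s_h$ of $S$, we have $R=k[a_1,\ldots,a_h]$ and $\bs=\sum a_is_i$. A field as a subscript denotes extension of scalars. We define
$$
T:E_\Omega\to E_\Omega,\qquad T(\omega):=C(\bs^{p-1}\omega).
$$
Then $V=(E_\Omega)^T$, and $G$ is the image of $\Aut(\Omega/\K)$ in $\GL(V)$. It is also the image of the fundamental group of any dense open subset of $|L|$ over which the cohomology is locally constant.

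Let $t\in\{1,2\}$. We write $T$ also for the operator $T^{\otimes t}$ on $E^{\otimes t}_\Omega$, whose space of fixed vectors is $V^{\otimes t}$. We call $\mu\in\Z_{\geq0}^h$ \emph{reduced} if all its entries are less than $p$. For $D\in E^{\otimes t}_\K$, there is a unique expansion
\begin{equation}\label{kappa}
T(D)=\sum_{\mu\text{ reduced}}a^{\mu/p}\,\kappa_\mu(D),\qquad\kappa_\mu(D)\in E^{\otimes t}_\K.
\end{equation}
If $D$ is a homogeneous polynomial of degree $j$, then $\kappa_\mu(D)$ is a homogeneous polynomial of degree $(t(p-1)+j-|\mu|)/p$. It is zero unless this number is a nonnegative integer. We regard a polynomial $D$ as a map $S\to E^{\otimes t}$, so that $D=D(\bs)$.

\begin{definition}
Let $U\subseteq V^{\otimes t}$ be a $G$-submodule. The \emph{hull} of $U$ is the smallest $\K$-subspace $\mc F\subseteq E^{\otimes t}_\K$ such that $U\subseteq\mc F_\Omega$. We denote by $\mc F_j$ the $k$-space of homogeneous polynomials of degree $j$ in $\mc F$.
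\end{definition}

The next lemma rests on the contraction of degrees by $p^{-1}$-linear maps, which was exploited by Anderson (\cite{And}). See \cite{BB} for the general theory of such modules.

\begin{lemma}\label{hulllem}
Let $\mc F$ be the hull of a $G$-submodule $U\subseteq V^{\otimes t}$.
\begin{enumerate}
\item[$(1)$] We have $\kappa_\mu(\mc F)\subseteq\mc F$ for all reduced $\mu$. In particular, $T(\mc F_\Omega)\subseteq\mc F_\Omega$.
\item[$(2)$] We have $(\mc F_\Omega)^T=U$.
\item[$(3)$] The space $\mc F$ is spanned over $\K$ by $\mc F_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ By Galois descent, $U_\Omega$ is spanned by its subspace $U'$ of vectors defined over the perfect closure of $\K$. This field has a $\K$-basis consisting of the monomials $a^\nu$ with $\nu\in(\Z[1/p]\cap[0,1))^h$. Write $u=\sum a^\nu u_\nu$ for $u\in U'$. The hull is spanned by the coefficients $u_\nu$. Since $u_\nu=(a^{-\nu}u)_0$, we have $\mc F=\{u_0\mid u\in U'\}$. Now $T(u)\in U'$, and
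$$
T(u)=\sum_{\nu,\mu}a^{(\nu+\mu)/p}\kappa_\mu(u_\nu).
$$
The exponents in this sum are distinct and lie in $[0,1)^h$. Thus $\kappa_\mu(u_0)\in\mc F$.

\noindent$(2)$ Choose $q=p^e$ such that $U_\Omega$ is defined by linear equations over $\K^{1/q}$. Composing these equations with $T^e$ and taking $q$-th powers, we see that $(T^e)^{-1}(U_\Omega)$ is defined by linear equations over $\K$. This subspace contains $U$, so it contains $\mc F_\Omega$. Hence every $T$-fixed vector of $\mc F_\Omega$ lies in $(U_\Omega)^T=U$.

\noindent$(3)$ Choose polynomials $D_1,\ldots,D_m$ spanning $\mc F$. Since $U=T^e(U)$, the $\Omega$-span of the vectors $T^e(D_i)$ contains $U$. Their coefficients with respect to the basis $a^\nu$ lie in $\mc F$ by $(1)$, so they span $\mc F$ by minimality. These coefficients are polynomials of degree at most
$$
\frac{t(q-1)+\deg D_i}{q},
$$
which is less than $t+1$ for large $q=p^e$.

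It remains to show that $\mc F$ contains the homogeneous components of its polynomials. For $\lambda\in k^\times$, extend the substitution $a\mapsto\lambda a$ to an automorphism of $\Omega$. It normalizes $\Aut(\Omega/\K)$ and carries $V$ to $V_{\lambda\bs}=\lambda V$. Thus $k^\times$ permutes the finitely many hulls of submodules of $V^{\otimes t}$. As $k^\times$ is divisible, it preserves each of them. Hence $\mc F$ is spanned by homogeneous polynomials of degree at most $t$, and we may multiply them by powers of $a_1$.
\end{proof}

The \emph{polarization} of a homogeneous polynomial map $P$ of degree $e$ on $S$ is the multilinear map whose value at $(\sigma_1,\ldots,\sigma_e)$ is the coefficient of $b_1\cdots b_e$ in $P(\sum b_i\sigma_i)$. Its values on basis vectors are the coefficients of the monomials $a^\mu$ in $P$, multiplied by $\mu!$. Note that $\mu!\neq0$ in $k$ exactly when $\mu$ is reduced. Thus Lemma \ref{hulllem} $(1)$ gives the following.

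\begin{lemma}\label{coeflem}
Let $\mc F$ be a hull and $D\in\mc F_j$, and put $P(s):=(s^{\boxtimes t})^{p-1}D(s)$. For any basis of $S$ and any reduced $\mu$, the operator $C$ maps the coefficient of $a^\mu$ in $P$ into $\mc F_0$. It also maps all values of the polarization of $P$ into $\mc F_0$.
\end{lemma}

We now estimate the order of $G$ by specializing to divisors with many singular points.

\begin{lemma}\label{speclem}
Let $s$ be a section of $L$ defined over an extension $k'$ of $k$, and form $V_s$ over an algebraic closure of $k'$. Then $\dim V_s\leq\dim V$, and the image in $\GL(V_s)$ of the absolute Galois group of $k'$ has order at most $|G|$.
\end{lemma}

\begin{proof}
In coordinates on $E$, the equation $T(\omega)=\omega$ reads $y_i^p=\sum_jH_{ij}y_j$ with $H_{ij}\in R$. It defines a finite flat $R$-scheme. Let $\K'$ be the finite normal extension of $\K$ generated by the coordinates of the elements of $V$, and $R'$ be the integral closure of $R$ in $\K'$. Then $\Aut(\K'/\K)=G$. By flatness, the scheme is covered over $R'$ by the sections given by the elements of $V$.

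Let $\mathfrak p\subseteq R$ be the prime ideal determined by $s$, and $\mathfrak p'$ be a prime of $R'$ above it. Then every element of $V_s$ is the reduction of an element of $V$ modulo $\mathfrak p'$. The residue field extension at $\mathfrak p'$ is normal, and its automorphism group is a quotient of the decomposition group of $\mathfrak p'$ in $G$. Both assertions follow.
\end{proof}

\begin{lemma}\label{orderlem}
There is a constant $c>0$ with the following property. For $d\gg0$, there is an integer $J\geq cd^n$ such that $\dim V\geq J$ and $|G|\geq J!$.
\end{lemma}

\begin{proof}
We first find $J\geq cd^n$ distinct points $z_1,\ldots,z_J$ such that the maps
\begin{equation}\label{jets}
S\to\bigoplus_j\mc O_X/\fm_{z_j}^{n+1}\quad\text{and}\quad E\to\bigoplus_j\mc O_X/\fm_{z_j}
\end{equation}
are surjective. Let $B$ be a very ample multiple of $A$, and $X\to\P^n$ be a finite generically \'etale projection defined by sections of $B$. Take a product of $n$ sets of cardinality $b$ in $\mathbb A^n$, translate it into the open set over which the projection is \'etale, and choose one preimage of each of its $J=b^n$ points. By Hermite interpolation in each variable, polynomials of degree at most $n(n+1)b$ have arbitrary $n$-jets at these points. Thus (\ref{jets}) is surjective provided that $L-n(n+1)bB$ and $K_X+L-n(n+1)bB$ are base point free. This allows $b$ to grow linearly in $d$.

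Consider the open subset of the space of unordered configurations of $J$ distinct points on which (\ref{jets}) is surjective. The sections of $L$ with multiplicity at least $n$ at all $J$ points form a vector bundle over it. Let $k'$ be the function field of this bundle, and $s$ be the tautological section. Since the space of ordered configurations is irreducible, the Galois group of $k'$ induces the full symmetric group on the points $z_j$.

At $z_j$, the section $s^{p-1}$ has multiplicity at least $n(p-1)$, so
$$
C(s^{p-1}\omega)(z_j)^p=\tau(s^{p-1})\,\omega(z_j).
$$
Here $\tau(s^{p-1})\neq0$, because the leading form of $s$ is generic and $\tau((x_1\cdots x_n)^{p-1})=1$. Therefore the second map in (\ref{jets}) is compatible with $p^{-1}$-linear operators, and the operator on each summand is bijective. By Subsection \ref{semisubsec}, $V_s$ surjects equivariantly onto a direct sum of $J$ lines, which are permuted by the Galois group in the same way as the points. We conclude by Lemma \ref{speclem}.
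\end{proof}

\section{Global sections via Cartier operators}\label{gensec}

In this section, we show that a hull containing a nonzero constant is as large as possible. We begin with a variant of the standard argument which produces sections from the trace of Frobenius and Serre vanishing (cf. \cite{Sch}).

Let $Y$ be a projective variety over $k$ with a very ample line bundle $\mc O(1)$ and absolute Frobenius $F_Y$. Let $\mc M$ be a nonzero coherent sheaf, and $\Theta$ be a finite set of $\mc O_Y$-linear maps $F_{Y*}\mc M\to\mc M$. For a coherent subsheaf $\mc M'$, we put $\Theta\mc M':=\sum_{\theta\in\Theta}\theta(\mc M')$. Each $\theta$ induces maps $H^0(\mc M(pj))\to H^0(\mc M(j))$.

\begin{lemma}\label{serrelem}
Assume that, for every nonzero coherent subsheaf $\mc M'\subseteq\mc M$, we have $\Theta^e\mc M'=\mc M$ for $e\gg0$. Then the following holds for $m\gg0$. If $E'\subseteq H^0(\mc M(m))$ is a nonzero subspace such that
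$$
\theta(fE')\subseteq E'\quad\text{for all }\theta\in\Theta\text{ and }f\in H^0(\mc O((p-1)m)),
$$
then $E'=H^0(\mc M(m))$.
\end{lemma}

\begin{proof}
The assumption implies $\Theta\mc M=\mc M$. By Serre vanishing, we can take $m$ so large that
\begin{equation}\label{onestep}
\bigoplus_{\theta\in\Theta}H^0(\mc M(pj))\to H^0(\mc M(j))
\end{equation}
is surjective for all $j\geq m$, and $F_{Y*}\mc O((p-1)m)$ is $0$-regular. By regularity, for every $j\geq0$, the space $H^0(\mc O((p-1)m+pj))$ is spanned by the products $fg^p$ with $f\in H^0(\mc O((p-1)m))$ and $g\in H^0(\mc O(j))$. By induction, $H^0(\mc O((p^e-1)m))$ is spanned by the products $f_0f_1^p\cdots f_{e-1}^{p^{e-1}}$ with $f_i\in H^0(\mc O((p-1)m))$.

Take $0\neq\omega\in E'$. Applying the condition on $E'$ repeatedly, we obtain
\begin{equation}\label{words}
\theta_{e-1}\cdots\theta_0(f\omega)\in E'\quad\text{for all }\theta_i\in\Theta\text{ and }f\in H^0(\mc O((p^e-1)m)).
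\end{equation}
Let $\mc M'$ be the image of $\omega:\mc O(-m)\to\mc M$, and choose $e_0$ with $\Theta^{e_0}\mc M'=\mc M$. The words of length $e_0$ in $\Theta$ give a surjection $\bigoplus F_{Y*}^{e_0}\mc O(-m)\to\mc M$. For $e\gg e_0$, its twist by $\mc O(p^{e-e_0}m)$ is surjective on global sections. Composing with $e-e_0$ maps of the form (\ref{onestep}), we see that the elements (\ref{words}) span $H^0(\mc M(m))$.
\end{proof}

Let $\iota$ be the exchange of the two factors of a tensor square. For a vector space $M$ and $\eps=\pm1$, we put
$$
M_\eps:=(1+\eps\iota)(M\otimes M).
$$
Thus $M_{-1}\simeq\bigwedge^2M$ for every $p$, and $M_{+1}\simeq\Sym^2M$ for odd $p$. For two sections $u,v$ of a line bundle on $X$, we write $u\wedge v:=u\boxtimes v-v\boxtimes u$.

\begin{lemma}\label{genlem}
For $d\gg0$, the following hold.
\begin{enumerate}
\item[$(1)$] If $E'\subseteq E$ is a nonzero subspace such that $C(u^{p-1}E')\subseteq E'$ for all $u\in S$, then $E'=E$.
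\item[$(2)$] If $E'\subseteq E_\eps$ is a nonzero subspace such that $C((u\wedge v)^{p-1}E')\subseteq E'$ for all $u,v\in S$, then $E'=E_\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let $t=1$ in case $(1)$ and $t=2$ in case $(2)$. Fix a very ample multiple $B$ of $A$ which separates $1$-jets at any two points. We can write
$$
L=L_0+(p-1)mB,
$$
where $L_0$ belongs to a fixed finite set of very ample multiples of $A$. It suffices to fix $L_0$ and prove the lemma for $m\gg0$.

The sections $(w^{\boxtimes t})^{p-1}$ with $w\in H^0(X,B)$ define a finite morphism $\varphi:X^t\to Y$ onto a subvariety $Y$ of a projective space. For $t=1$, it is an isomorphism. For $t=2$, it is invariant under $\iota$, and the image of $(x,y)$ determines the set $\{x,y\}$. Moreover, it is unramified off the diagonal, since $w$ has arbitrary $1$-jets at $x$ and $y$ and $p-1$ is invertible. Thus $k(Y)$ is the fixed field of $\iota$.

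Put $\mc E:=\mc O_X(K_X+L_0)^{\boxtimes t}$. Let $\pi$ be the identity of $\varphi_*\mc E$ for $t=1$, and $\pi:=1+\eps\iota$ for $t=2$. The image $\mc M$ of $\pi$ is torsion-free of rank one on $Y$. For $m\gg0$, the space $H^0(\mc M(m))$ is $E$ or $E_\eps$, respectively. Consider the operators $\omega\mapsto C(\theta\omega)$ on $\mc E$, where
$$
\theta=u^{p-1}\ \ (t=1),\qquad\theta=(u\wedge v)^{p-1}\ \ (t=2),
$$
and $u,v\in H^0(X,L_0)$. They commute with $\pi$. Let $\Theta$ be the set of operators given by finitely many such $\theta$ which span the others.

We check the assumption of Lemma \ref{serrelem}. Let $\mc M'\subseteq\mc M$ be a nonzero coherent subsheaf. Locally on $Y$, there is a nonzero function $f$ with $f\mc M\subseteq\mc M'$, and then $\Theta^e\mc M'$ contains $\pi(\Theta^e(f\mc E))$. The sheaves $\Theta^e(f\mc E)$ are coherent on the corresponding open subset of $X^t$. We claim that, at each point, they equal $\mc E$ for $e\gg0$, and that $\Theta\mc E=\mc E$. By quasi-compactness, the claim implies the assumption.

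Note that a word of length $e$ acts by
$$
\omega\mapsto C^e\big(\theta_0\theta_1^p\cdots\theta_{e-1}^{p^{e-1}}\omega\big).
$$
If $t=1$ or the point is off the diagonal, then some $\theta$ is a unit there, and the claim follows from (\ref{fedder}). At a point of the diagonal, the sections $u\wedge v$ generate its ideal. Since $n\geq2$, two of them, say $z_1$ and $z_2$, are part of a system of local coordinates. Put $q=p^e$, and choose $\theta_0=\cdots=\theta_{e-2}=z_1^{p-1}$ and $\theta_{e-1}=z_2^{p-1}$. The resulting multiplier is
$$
z_1^{q/p-1}z_2^{q-q/p}.
$$
For $e\gg0$, the power series of $f$ has a monomial whose exponents are all less than $q/p$. If $f=1$, this already holds for $e=1$. The product of that monomial with the multiplier has all exponents less than $q$, so the claim follows from (\ref{fedder}) again.

Finally, for $m\gg0$, the space $H^0(Y,\mc O((p-1)m))$ is spanned by sections $(w^{\boxtimes t})^{p-1}$, where $w$ is a product of $(p-1)m$ sections of $B$. Multiplying such a section by $\theta$ gives $(uw)^{p-1}$ or $(uw\wedge vw)^{p-1}$, with $uw,vw\in S$. Hence $E'$ satisfies the condition of Lemma \ref{serrelem}.
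\end{proof}

\begin{theorem}\label{constthm}
Let $d\gg0$, and $U$ be a proper $G$-submodule of $V$ or of $V_\eps$. Then its hull $\mc F$ satisfies $\mc F_0=0$.
\end{theorem}

\begin{proof}
Let $\omega\in\mc F_0$. If $U\subseteq V$, then Lemma \ref{coeflem} gives $C(u^{p-1}\omega)\in\mc F_0$ for all $u\in S$. If $U\subseteq V_\eps$, then $\mc F_0\subseteq E_\eps$. For linearly independent $u,v\in S$, choose a basis with $s_1=u$ and $s_2=v$. The coefficient of $a_1^{p-1}a_2^{p-1}$ in $(\bs\boxtimes\bs)^{p-1}$ is
$$
\sum_{i=0}^{p-1}\binom{p-1}{i}^2(u\boxtimes v)^i(v\boxtimes u)^{p-1-i}=(u\wedge v)^{p-1}.
$$
Thus Lemma \ref{coeflem} gives $C((u\wedge v)^{p-1}\omega)\in\mc F_0$.

If $\mc F_0\neq0$, then Lemma \ref{genlem} shows that $\mc F$ is $E_\K$ or $(E_\eps)_\K$, respectively. By Lemma \ref{hulllem} $(2)$, $U$ is then $V$ or $V_\eps$, a contradiction.
\end{proof}

\section{Invariant subspaces via differential operators}\label{irrsec}

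In this section, we prove Theorem \ref{main1}. Let $\mc H$ be the space of $\mc O_X^p$-linear maps $\mc O_X(L)\to\mc O_X(K_X+L)$, that is,
$$
\mc H:=\Hom\left(F_*\mc O_X(L),F_*\mc O_X(K_X+L)\right).
$$
Since $S$ generates $F_*\mc O_X(L)$, we can regard $\mc H$ as a subspace of $\Hom_k(S,E)$. By the projection formula, $\dim\mc H$ depends only on $d$ modulo $p$.

For $D\in\Hom_k(S,E)$, we define a function $D^\flat:S\to E$ by
$$
D^\flat(s):=C(s^{p-1}D(s)).
$$
By (\ref{kappa}), $D^\flat$ is linear if and only if $\kappa_\mu(D)=0$ for all reduced $\mu$ with $|\mu|=p$. In terms of the polarization, this means that
\begin{equation}\label{polar}
C\Big(\sum_{i=1}^p\sigma_1\cdots\widehat{\sigma_i}\cdots\sigma_p\,D(\sigma_i)\Big)=0\quad\text{for all }\sigma_1,\ldots,\sigma_p\in S.
\end{equation}
In this case, $T(D(\bs))=D^\flat(\bs)$ and $D^\flat=\kappa_0(D)$.

\begin{lemma}\label{locallem}
If $D\in\Hom_k(S,E)$ satisfies {\rm(\ref{polar})}, then $D$ and $D^\flat$ belong to $\mc H$. If moreover $p$ is odd, then $D$ is a differential operator of order at most one.
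\end{lemma}

\begin{proof}
Suppose that $\sigma_p$ vanishes in $Q_x$. Evaluating (\ref{polar}) at $x$ gives $\tau(\sigma_1\cdots\sigma_{p-1}D(\sigma_p))=0$. The product $\sigma_1\cdots\sigma_{p-1}$ is an arbitrary element of $Q_x$, so $D(\sigma_p)$ vanishes in $Q_x$. Hence the bundle map $S\otimes\mc O\to F_*\mc O_X(K_X+L)$ induced by $D$ kills the kernel of $S\otimes\mc O\to F_*\mc O_X(L)$ in every fiber. Thus $D\in\mc H$.

The identity (\ref{polar}) can now be checked in the algebras $Q_x$, so it holds for all local sections. Consequently, $s\mapsto C(s^{p-1}D(s))$ is additive on local sections. It commutes with multiplication by $f^p$ for every local function $f$, and so $D^\flat\in\mc H$.

Let $p$ be odd, and trivialize the bundles locally. Multiplication by a function satisfies (\ref{polar}), so we may assume $D(1)=0$. Taking all but two, and then all but three, of the $\sigma_i$ equal to $1$, we get
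$$
\tau(gD(f)+fD(g))=0\quad\text{and}\quad\tau(ghD(f)+fhD(g)+fgD(h))=0
$$
for all $f,g,h\in Q_x$. By the first identity, $\tau(fgD(h))=-\tau(hD(fg))$. The second then gives $D(fg)=gD(f)+fD(g)$ in $Q_x$. This holds for every $x$, so $D$ is a derivation.
\end{proof}

\begin{definition}
A subspace $\mc D'\subseteq\Hom_k(S,E)$ is \emph{stable} if $D^\flat\in\mc D'$ for every $D\in\mc D'$. A sum of stable subspaces is stable, and we denote the largest one by $\mc D$.
\end{definition}

By Lemma \ref{locallem}, we have $\mc D\subseteq\mc H$. The operator $D\mapsto D^\flat$ on $\mc D$ is $p^{-1}$-linear, and the evaluation map $\mc D_\Omega\to E_\Omega$, $D\mapsto D(\bs)$, intertwines it with $T$. We denote the image of this map by $\mc N$. By Subsection \ref{semisubsec},
\begin{equation}\label{defN}
N:=\mc N^T=\{D(\bs)\mid D\in\mc H,\ D^\flat=D\},\qquad\dim_{\F_p}N\leq\dim_k\mc H.
\end{equation}

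We now prove Theorem \ref{main1} as Theorem \ref{irrthm}.

\begin{theorem}\label{irrthm}
For $d\gg0$, the following hold.
\begin{enumerate}
\item[$(1)$] Every proper $G$-submodule of $V$ is contained in $V^G$.
\item[$(2)$] We have $V^G=N$, and its dimension is bounded independently of $d$.
\item[$(3)$] If $p$ is odd, then every $D\in\mc H$ with $D^\flat=D$ is a differential operator of order at most one.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $U$ be a proper submodule with hull $\mc F$. By Theorem \ref{constthm}, $\mc F_0=0$. For $D\in\mc F_1$, we therefore have $\kappa_\mu(D)=0$ when $|\mu|=p$, and $D^\flat=\kappa_0(D)\in\mc F_1$. Thus $\mc F_1$ is stable. Since it spans $\mc F$ by Lemma \ref{hulllem} $(3)$, we get $\mc F_\Omega\subseteq\mc N$ and $U\subseteq N$.

The vectors in $N$ are defined over $\K$, so $N\subseteq V^G$. This proves $(1)$. By Lemma \ref{orderlem}, $\dim V\geq2$. Hence every fixed vector spans a proper submodule, and it lies in $N$. Together with (\ref{defN}), this proves $(2)$. Finally, $(3)$ follows from Lemma \ref{locallem}.
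\end{proof}

\section{Monodromy modulo $p$ via tensor squares}\label{modpsec}

In this section, we prove Theorem \ref{main2}. The idea of recognizing a monodromy group from small tensor powers comes from Larsen's alternative (see \cite{KatzLarsen}). Throughout this section, $d\gg0$, and we put
$$
W:=V/N\quad\text{and}\quad r:=\dim W.
$$
By Theorem \ref{irrthm} and Lemma \ref{orderlem}, $W$ is irreducible and $r\to\infty$ as $d\to\infty$.

We first determine the linear polynomials in a hull without constants.

\begin{lemma}\label{linearlem}
Let $\mc F$ be the hull of a $G$-submodule of $V\otimes V$. If $\mc F_0=0$, then
$$
\mc F_1\subseteq\mc D\otimes E+E\otimes\mc D.
$$
\end{lemma}

\begin{proof}
Let $D\in\mc F_1$. For $\sigma_1,\ldots,\sigma_{2p-1}\in S$ and a set of indices $I$, write $\sigma_I:=\prod_{i\in I}\sigma_i$. By Lemma \ref{coeflem},
$$
C\Big(\sum(\sigma_I\boxtimes\sigma_{I'})D(\sigma_i)\Big)=0,
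$$
where the sum is over all partitions $\{1,\ldots,2p-1\}=I\sqcup I'\sqcup\{i\}$ with $|I|=|I'|=p-1$.

Fix points $x\neq y$. Choose $\sigma_1,\ldots,\sigma_p$ vanishing in $Q_y$, and $\sigma_{p+1},\ldots,\sigma_{2p-1}$ vanishing in $Q_x$. When we evaluate at $(x,y)$, only the terms with $I'=\{p+1,\ldots,2p-1\}$ survive. Since $\sigma_{I'}$ is then an arbitrary element of $Q_y$, we obtain
\begin{equation}\label{partial}
(\tau\otimes1)\Big(\sum_{i=1}^p(\sigma_1\cdots\widehat{\sigma_i}\cdots\sigma_p\otimes1)\,D(\sigma_i)\Big)=0\quad\text{in }Q_y.
\end{equation}
If $\sigma_p$ also vanishes in $Q_x$, then (\ref{partial}) shows that $D(\sigma_p)$ vanishes in $Q_x\otimes Q_y$. Hence, off the diagonal, $D$ factors through a map of vector bundles
$$
\mathrm{pr}_1^*F_*\mc O_X(L)\oplus\mathrm{pr}_2^*F_*\mc O_X(L)\to F_*\mc O_X(K_X+L)\boxtimes F_*\mc O_X(K_X+L).
$$
The diagonal has codimension $n\geq2$, so this map extends across it. Fix a basis $\{\omega_j\}$ of $E$. By the K\"unneth formula,
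\begin{equation}\label{decomp}
D=\sum_jD_j\otimes\omega_j+\sum_j\omega_j\otimes D_j'\qquad\text{with }D_j,D_j'\in\mc H.
\end{equation}
This expression is unique because $S\to Q_x\oplus Q_y$ is surjective.

For $\sigma_1,\ldots,\sigma_p\in Q_x$, put
$$
c_j:=\tau\Big(\sum_i\sigma_1\cdots\widehat{\sigma_i}\cdots\sigma_p\,D_j(\sigma_i)\Big).
$$
Lifting the $\sigma_i$ to sections vanishing in $Q_y$, we see from (\ref{partial}) that $\sum c_j\omega_j$ vanishes in $Q_y$ for every $y\neq x$. Hence all $c_j$ are zero, so each $D_j$ satisfies (\ref{polar}). By symmetry, so does each $D_j'$.

For $|\mu|=p-1$, it follows that
$$
\kappa_\mu(D)=\sum_jD_j^\flat\otimes\kappa_\mu(\omega_j)+\sum_j\kappa_\mu(\omega_j)\otimes(D_j')^\flat.
$$
Here $\kappa_\mu(D)\in\mc F_1$, $\kappa_\mu(\omega_j)\in E$, and $D_j^\flat,(D_j')^\flat\in\mc H$ by Lemma \ref{locallem}. Let $\mc D'$ be the span of all the $D_j$, as $D$ runs over $\mc F_1$. By the uniqueness of (\ref{decomp}), we have
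$$
\sum_jD_j^\flat\otimes\kappa_\mu(\omega_j)\in\mc D'\otimes E\quad\text{for all }\mu\text{ with }|\mu|=p-1.
$$
The $p^{-1}$-linear map $\omega\mapsto(\kappa_\mu(\omega))_\mu$ is injective on $E$, because the pairing on each $Q_x$ is perfect. Thus the tuples $(\kappa_\mu(\omega_j))_\mu$ are linearly independent, and $D_j^\flat\in\mc D'$ for all $j$. Therefore $\mc D'$ is stable, and $D_j\in\mc D$. The same argument applies to $D_j'$.
\end{proof}

The following is the main ingredient of the proof of Theorem \ref{main2}.

\begin{theorem}\label{squarethm}
Every proper $G$-submodule of $\bigwedge^2W$ has dimension at most $r$. If $p$ is odd, then the same holds for $\Sym^2W$.
\end{theorem}

\begin{proof}
Let $\overline U$ be a proper submodule of $W_\eps$, and $U$ be its preimage under the surjection $V_\eps\to W_\eps$. Let $\mc F$ be the hull of $U$. By Theorem \ref{constthm}, $\mc F_0=0$.

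Put $\overline E:=E_\Omega/\mc N$, so that $\overline E^{\,T}=W$. By Lemma \ref{linearlem}, $\mc F_1$ maps to zero in $\overline E\otimes\overline E$. For $D\in\mc F_2$ and $\mu\neq0$, the polynomial $\kappa_\mu(D)$ lies in $\mc F_1$ or $\mc F_0$. By (\ref{kappa}), the natural map
$$
\mc F_2\otimes_k\Omega\to\overline E\otimes\overline E
$$
therefore intertwines the $p^{-1}$-linear extension of $\kappa_0$ with $T$. By Lemma \ref{hulllem} $(3)$, its image contains $\overline U$. By Subsection \ref{semisubsec}, every $T$-fixed vector in the image comes from a fixed vector of $\kappa_0$ in $\mc F_2$ itself. Such a vector is defined over $\K$, so $G$ acts trivially on $\overline U$.

Thus $\overline U\subseteq\Hom_G(W^*,W)$. As $W^*$ is irreducible, a $G$-homomorphism from $W^*$ is determined by the image of one nonzero vector. Hence $\dim\overline U\leq r$.
\end{proof}

Now we prove Theorem \ref{main2} as Theorem \ref{modpthm}.

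\begin{theorem}\label{modpthm}
For $d\gg0$, the group $G\cap\SL(V)$ is the pointwise stabilizer of $N=V^G$ in $\SL(V)$.
\end{theorem}

\begin{proof}
Let $H$ be the image of $G$ in $\GL(W)$, and $G_0$ be the kernel. Since $G$ fixes $N$ pointwise, the map $\gamma\mapsto\gamma-1$ embeds $G_0$ in $\Hom(W,N)$. By Lemma \ref{orderlem},
$$
|H|\geq J!\,p^{-r\dim N}\quad\text{with }J\geq cd^n.
$$
On the other hand, $r\leq\dim E=O(d^n)$ and $\dim N$ is bounded. Thus $|H|>p^{4r}$ for $d\gg0$.

Suppose that $H$ does not contain $\SL(W)$. In each case of Theorem \ref{althm}, we find a proper submodule of $\bigwedge^2W$, or of $\Sym^2W$ with $p$ odd, of dimension at least $r^2/8$.

\noindent$(1)$ If $m\geq2$, we take $\sum_{i\neq j}W_i\wedge W_j\subsetneq\bigwedge^2W$. Its dimension is $r(r-m)/2$. If $m=1$ and $p$ is odd, we take $\sum_{i\neq j}W_i\cdot W_j\subsetneq\Sym^2W$, of dimension $r(r-1)/2$. If $m=1$ and $p=2$, then $H$ permutes a basis and fixes the sum of its elements, which is impossible by irreducibility.

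\noindent$(2)$ We take the kernel of the surjection $\bigwedge^2_{\F_p}W\to\bigwedge^2_{\F}W$. It is proper since $m\geq2$, and its dimension is $r(r-m)/2$ with $m\leq r/2$.

\noindent$(3)$ We take the kernel of the surjection
$$
\textstyle\bigwedge^2W\to\bigwedge^2W_1\otimes\Sym^2W_2,\qquad(u\otimes v)\wedge(u'\otimes v')\mapsto(u\wedge u')\otimes vv'.
$$
Its dimension is $\binom{m_1+1}{2}\binom{m_2}{2}\geq r^2/8$, where $m_i=\dim W_i$.

\noindent$(4)$ We take the hyperplane in $\bigwedge^2W$ or $\Sym^2W$ defined by the form.

Each of these submodules contradicts Theorem \ref{squarethm}. Hence $H\supseteq\SL(W)$.

It remains to show that $G_0=\Hom(W,N)$. The group $G_0$ is an $H$-submodule of $W^*\otimes N$, and $W^*$ is absolutely irreducible. Thus $G_0=W^*\otimes N'$ for a subspace $N'\subseteq N$. Then $G$ acts on $V/N'$ through $H$. The index of $\SL(W)$ in $H$ is prime to $p$, so Theorem \ref{slthm} $(1)$ gives $H^1(H,W^*)=0$. Hence the sequence of $G$-modules
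$$
0\to N/N'\to V/N'\to W\to0
$$
splits. The preimage in $V$ of a complement of $N/N'$ is a submodule not contained in $N$. By Theorem \ref{irrthm}, it equals $V$, and so $N'=N$.
\end{proof}

\section{The $p$-adic monodromy via reduction modulo $p$}\label{padicsec}

In this section, we prove Theorem \ref{main3} and Corollary \ref{maincor}. We first prove Theorem \ref{main3} as Theorem \ref{padicthm}, in a form which also allows $p=2$.

\begin{theorem}\label{padicthm}
Assume that $H^n(X,\Z_p)$ is torsion-free, and let $d\gg0$. If
\begin{equation}\label{smallN}
V^G=\bs\cdot H^0(X,K_X)^C,
\end{equation}
then the monodromy group of $\Lambda$ contains $\SL(\Lambda)$. The equality {\rm(\ref{smallN})} holds if $p$ is odd and $\cup\,c_1(L):H^0(X,\Omega_X^{n-1})\to H^1(X,\Omega_X^n)$ is injective.
\end{theorem}

\begin{proof}
Since $H^n(X,\Z_p)$ is torsion-free, the sequence (\ref{vanseq}) remains exact modulo $p$. By Subsection \ref{etalesubsec} and (\ref{smallN}), we get $\Lambda/p\Lambda\simeq W^*$. Let $\Gamma\subseteq\GL(\Lambda)$ be the monodromy group, which is closed. By Theorem \ref{modpthm}, its reduction contains the perfect group $\SL(W^*)$. Hence the closure of $[\Gamma,\Gamma]$ is a subgroup of $\SL(\Lambda)$ surjecting onto $\SL(W^*)$. It equals $\SL(\Lambda)$ by Theorem \ref{slthm} $(2)$.

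For the last assertion, let $D\in\mc H$ satisfy $D^\flat=D$. By Theorem \ref{irrthm} $(3)$, $D$ is a global section of the middle term of the symbol sequence
$$
0\to\Omega_X^n\to\mathrm{Diff}^{\leq1}(L,K_X+L)\to\Omega_X^{n-1}\to0.
$$
The connecting homomorphism of this sequence is, up to sign, the cup product with $c_1(L)$. Thus the symbol of $D$ vanishes, and $D$ is the multiplication by some $\beta\in H^0(X,K_X)$. Then $D^\flat$ is the multiplication by $C(\beta)$. Now (\ref{smallN}) follows from Theorem \ref{irrthm} $(2)$.
\end{proof}

The following examples show how additional fixed vectors arise.

\begin{example}\label{logex}
Let $X$ be an ordinary abelian variety, and suppose that $p$ divides $d$. Then $H^n(X,\Z_p)$ is torsion-free, and $L$ carries the canonical connection $\nabla$ of a Frobenius pullback. Let $\alpha$ be a nonzero invariant $(n-1)$-form fixed by the Cartier operator. The operator $D(s):=\alpha\wedge\nabla s$ satisfies $D^\flat=D$, since $\alpha\wedge ds/s$ is locally fixed by $C$. It is not a multiplication operator. Hence the dual of $\Lambda/p\Lambda$ has a nonzero fixed vector, and the monodromy group does not contain $\SL(\Lambda)$ for $d\gg0$.
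\end{example}

\begin{example}\label{twoex}
Let $p=2$, and suppose that $K_X+L\sim2M$ for some divisor $M$. Since $L\sim K_X+2(M-K_X)$, we have $C(s)\in H^0(X,M)$ for $s\in S$. The operator $D(s):=C(s)^2$ belongs to $\mc H$, and
$$
D^\flat(s)=C(s\,C(s)^2)=C(s)^2=D(s).
$$
Thus $C(\bs)^2$ is a fixed vector. For $X=\P^2$, the condition says that the degree is odd, which is the case found in \cite[Theorem 4.2]{CEZ}.
\end{example}

We finally apply Theorem \ref{padicthm} to class groups. The passage from monodromy to moments is the usual one (cf. \cite{EVW}).

\begin{corollary}\label{clcor}
Let $X$ be a smooth projective geometrically connected surface over $\F_q$ of odd characteristic $p$ with $H^1(X_{\overline\F_q},\F_p)=0$ and $H^0(X,\Omega_X^1)=0$. Let $A$ be an ample divisor, and $M$ be a finite abelian $p$-group. For every sufficiently large $d$, the average number of injections $M\to\Jac(Y)(\F_{q^\nu})$ over the smooth curves $Y\in|dA|(\F_{q^\nu})$ tends to $1$ as $\nu\to\infty$.
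\end{corollary}

\begin{proof}
The vanishing of $H^1(X,\F_p)$ implies that $H^1(X,\Z_p)=0$ and that $H^2(X,\Z_p)$ is torsion-free. Thus Theorem \ref{padicthm} applies to $\Lambda=H^1(Z,\Z_p)$, which is dual to the $p$-adic Tate module of $\Jac(Z)$. Take $d$ so large that the rank $r$ of $\Lambda$ exceeds the minimal number of generators of $M$.

Choose $e$ with $p^eM=0$. Let $\mc U\subseteq|dA|$ be the dense open set of smooth curves of $p$-rank $r$. Over $\mc U$, the maximal \'etale quotient of the $p^e$-torsion of the Jacobian is finite \'etale. Let $\mc U_M\to\mc U$ be the finite \'etale cover parametrizing injections of $M$ into this quotient. The group $\GL_r(\Z/p^e)$ acts transitively on the injections $M\to(\Z/p^e)^r$. The image of an injection lies in a proper free direct summand, so its stabilizer contains elements of every determinant. Hence $\SL_r(\Z/p^e)$ is also transitive, and $\mc U_M$ is geometrically irreducible.

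By the Lang-Weil estimate, $|\mc U_M(\F_{q^\nu})|/|\mc U(\F_{q^\nu})|$ tends to $1$. This ratio is the required average over $\mc U$. The smooth curves outside $\mc U$ have density tending to zero, and the number of injections for each of them is bounded in terms of $M$ and the genus. Thus they do not affect the limit.
\end{proof}

\end{document}
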